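\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dimF}{\dim_{\mathbb F}}
\newcommand{\dimH}{\dim_{\mathbb H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

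\title{\bf Fourier dimension and the genus of linear patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much Fourier decay is needed to force a solution of a prescribed translation-invariant linear equation. We show that a set of Fourier dimension greater than $1/g$ contains a solution in distinct points of every equation of genus $g$. The threshold $1/g$ is best possible for almost every such equation, whatever the signs of its coefficients. The same construction shows that Ruzsa's genus bound for solution-free sets of integers is asymptotically sharp for almost all integer equations.

We then turn to individual equations of genus one. If the largest solution-free subset of $\{1,\dots,N\}$ has size $N^{\gamma+o(1)}$, we construct a solution-free Salem set of dimension $2\gamma/(1+\gamma)$. For every such equation in four variables, no larger Fourier dimension is possible. The corresponding exact formula holds for similar copies of any triangle in the plane. It implies that all but countably many shapes can be avoided by Salem sets of dimension $2$, and all but finitely many by Salem sets of dimension greater than $2-\eps$.
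\end{abstract}

\tableofcontents

\section{Introduction}

How large must a set be before it has to contain a solution of a given linear equation? In the integers, the answer depends strongly on the equation. A subset of $\{1,\dots,N\}$ with only trivial solutions of $x+y=z+w$ has $O(N^{1/2})$ elements, whereas for $x+y=2z$ it may have $N^{1-o(1)}$ elements \cite{SS,Behrend}. Ruzsa \cite{Ruzsa} attributed the difference to an invariant $g$ of the equation, called its genus. He proved the upper bound $O(N^{1/g})$ and asked whether the exponent $1/g$ is always correct. This is open even for $3x+y=2z+2w$, which has genus one; see \cite{HS} and \cite[Problem 16]{Green}.

In the continuum, Hausdorff dimension does not distinguish between equations: a set of full Hausdorff dimension can be rationally independent \cite{Mathe}; see also \cite{Keleti,Maga}. Fourier dimension does distinguish between them. For a Borel set $E\subset\R^d$, the \emph{Fourier dimension} $\dimF E$ is the supremum of those $s\le d$ for which $E$ carries a probability measure $\mu$ with
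\begin{equation}\label{decay}
|\wh\mu(\xi)|\le C\jb{\xi}^{-s/2},\qquad \jb{\xi}:=1+|\xi|.
\end{equation}
It never exceeds the Hausdorff dimension $\dimH E$. A compact set for which the two agree is a \emph{Salem set}.

\L aba and Pramanik \cite{LabaP} found three-term progressions under quantitative versions of \eqref{decay} and of a ball condition. Shmerkin \cite{Shmerkin} showed that dimension alone is not enough, by constructing a progression-free Salem set of dimension $1$. Liang and Pramanik \cite{LP} extended his construction to all equations $m_1x_1+\dots+m_vx_v=(m_1+\dots+m_v)x_0$ with positive integers $m_i$. They also proved that Fourier dimension above $2/(v+1)$ forces a solution of \emph{some} equation of this type. They left open the equations with at least two variables on each side. For integer equations in $k$ variables, the constructions of K\"orner \cite{Korner} and Denson \cite{Denson} give avoiding sets of Fourier dimension $1/(k-1)$. For $k=4$, Cruz \cite{Cruz} obtained $1/2$ and left open whether this is sharp.

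This article is concerned with the exact threshold for a prescribed equation. To treat the line and the plane together, we let $\K$ be $\R$ or $\CC$ and put $d=\dim_\R\K$. A \emph{form} is a function
\[
L(x)=L_a(x)=a_1x_1+\dots+a_kx_k,\qquad k\ge3,\quad a_i\in\K\setminus\{0\},\quad a_1+\dots+a_k=0.
\]
The variables may lie in any vector space over $\K$.

\begin{definition}\label{def}
Let $L$ be a form and $\cL$ a finite nonempty family of forms.
\begin{itemize}
\item The \emph{genus} of $L$ is the largest number of blocks in a partition of $\{1,\dots,k\}$ such that $\sum_{i\in I}a_i=0$ for each block $I$. A real form is \emph{convex} if all its coefficients but one have the same sign.
\item A zero $x$ of $L$ is \emph{proper} if its entries are distinct. It is \emph{trivial} if $\sum_{i:\,x_i=u}a_i=0$ for every $u$. In genus one, the trivial zeros are the constant ones.
\item A set is \emph{$L$-free} if every zero of $L$ with entries in the set is trivial, and \emph{$\cL$-free} if it is $L$-free for each $L\in\cL$. For an integer form, $r_L(N)$ is the largest size of an $L$-free subset of $\{1,\dots,N\}$.
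\item The \emph{Fourier threshold} $\sigma(\cL)$ is the supremum of $\dimF E$ over compact sets $E\subset\K$ containing no proper zero of any $L\in\cL$. We write $\sigma(L)$ for $\sigma(\{L\})$.
\end{itemize}
\end{definition}

Our existence results produce proper zeros, and our constructions produce free sets. Both therefore hold under either of the usual meanings of ``nontrivial solution''. For real forms we take $\K=\R$ unless stated otherwise.

\subsection{Statement of results}

\subsubsection{The genus threshold}

The first result shows that the genus always bounds the Fourier threshold.

\begin{theorem}\label{t-genus}
Let $L$ be a real form of genus $g$. Every Borel set $E\subset\R$ with $\dimF E>1/g$ contains a proper zero of $L$.
\end{theorem}

\emph{Is the genus the only obstruction?} For typical coefficients it is, both in the continuum and in the integers. Let $\cP=\{I_1,\dots,I_g\}$ be a partition of $\{1,\dots,k\}$ into blocks of size at least two, and set
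\[
V_\cP:=\Bigl\{a\in\R^k:\ \sum_{i\in I_j}a_i=0\text{ for }1\le j\le g\Bigr\}.
\]
Every real form of genus $g$ comes from one of these spaces. Omitting one index from each block gives $k-g$ coordinates on $V_\cP$.

\begin{theorem}\label{t-generic}
There are a constant $C=C(k)$ and nonzero integer polynomials $\Pi_1,\Pi_2,\dots$ on $V_\cP$, with $\deg\Pi_n\le\exp(Cn^k)$, that have the following property. If $a\in V_\cP$ and $\Pi_n(a)\neq0$, then $L=L_a$ is a form of genus $g$, and
\begin{enumerate}[\rm(a)]
\item there is an $L$-free Salem set of dimension at least $1/g-C/n$;
\item if $a\in\Z^k$, then $r_L(N)\ge N^{1/g-C/n}$ for all sufficiently large $N$.
\end{enumerate}
If $\Pi_n(a)\ne0$ for every $n$, then there is an $L$-free Salem set of dimension $1/g$.
\end{theorem}

\begin{corollary}\label{c-generic}
For Lebesgue almost every $a\in V_\cP$, we have $\sigma(L_a)=1/g$, and the supremum is attained by a Salem set. Moreover, all but a proportion $O_k(H^{-1/2})$ of the points $a\in V_\cP\cap\Z^k$ with $\max|a_i|\le H$ define forms of genus $g$ for which
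\[
r_{L_a}(N)\ge N^{1/g-C'(\log H)^{-1/k}}\quad\text{for all sufficiently large }N.
\]
Here $H\ge2$, and $C'$ depends only on $k$.
\end{corollary}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item When $g=1$, the corollary says that almost every translation-invariant equation can be avoided by a full-dimensional Salem set. No condition is placed on the signs, so this settles almost all of the linear equations left open in \cite{LP}.
\item The closest discrete result is due to Ko\'sciuszko \cite{Kosciuszko}, who found nearly optimal sets for random \emph{symmetric} equations. This is the case in which every block has two elements. In genus one, Ruzsa \cite[Theorem 7.5]{Ruzsa} obtained exponents near $1$ for special non-convex forms that are congruent to a convex form modulo a large integer. The general lower bounds in \cite{Ruzsa,HS} have exponents close to $1/2$ for $k=4$, and close to $1/(k-1)$ or $1/(k-2)$ for larger $k$.
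\item Gir\~ao, Hurley, Illingworth and Michel \cite{GHIM} proved that a subset of $\{1,\dots,N\}$ without proper zeros has size $O(N^{1/2})$ when $g\ge2$. By examples in \cite{Ruzsa}, the exponent $1/2$ cannot be replaced by $1/g$ when $g\ge3$. In that range the integer analogue of Theorem \ref{t-genus} is false.
\end{enumerate}

\subsubsection{An exact formula in genus one}

Theorem \ref{t-generic} does not determine the threshold of any particular integer equation. Shmerkin's method converts free sets of size $N^\gamma$ into Salem sets of dimension $\gamma$. \emph{Is this the best possible conversion?} It is not, and for small $k$ we can identify the best one.

For a finite set $A\subset\K^m$, let $L(A):=a_1A+\dots+a_kA$ and $\cL(A):=\bigcup_{L\in\cL}L(A)$. Define
\begin{equation}\label{gamma}
\gamma(\cL):=\sup\Bigl\{\frac{\log|A|}{\log|\cL(A)|}:\ m\ge1,\ A\subset\K^m\text{ finite and $\cL$-free},\ |A|\ge2\Bigr\}.
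\end{equation}
Since $\{0,1\}$ is free and $|\cL(A)|\ge|A|$, we have $0<\gamma(\cL)\le1$. For an integer form of genus one, this is Ruzsa's exponent: $r_L(N)=N^{\gamma(L)+o(1)}$, by Lemma \ref{l-compress}.

\begin{theorem}\label{t-construct}
Let $\cL$ be a finite family of forms of genus one over $\K$, and let $\gamma=\gamma(\cL)$. There is an $\cL$-free Salem set $E\subset\K$ of dimension $2d\gamma/(1+\gamma)$.
\end{theorem}

\begin{theorem}\label{t-converse}
Suppose in addition that all forms in $\cL$ have three variables, or that $\K=\R$ and all have four variables. Then every compact $E\subset\K$ with $\dimF E>2d\gamma/(1+\gamma)$ contains a proper zero of some $L\in\cL$. Consequently
\[
\sigma(\cL)=\frac{2d\,\gamma(\cL)}{1+\gamma(\cL)}.
\]
\end{theorem}

In four variables, the problem of Liang and Pramanik is therefore equivalent to the problem of Ruzsa.

\begin{corollary}\label{c-four}
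Let $L$ be an integer form of genus one in four variables. Then $\sigma(L)\ge2/3$. A Salem set of dimension $1$ without proper zeros of $L$ exists if and only if $r_L(N)=N^{1-o(1)}$. For $L=3x+y-2z-2w$, we have $\sigma(L)>0.718$.
\end{corollary}

For $t\in\CC\setminus\R$, put $L_t(x,y,z)=(1-t)x+ty-z$ and $\cL_t=\{L_t,L_{\bar t}\}$. A planar set is $\cL_t$-free exactly when it contains no similar copy of $\{0,1,t\}$, in either orientation. Chan, \L aba and Pramanik \cite{CLP} found such copies under quantitative hypotheses on a measure. When only the dimension is prescribed, the answer is as follows.

\begin{corollary}\label{c-triangle}
The largest Fourier dimension of a compact planar set with no similar copy of $\{0,1,t\}$ is $4\gamma(\cL_t)/(1+\gamma(\cL_t))$, and it is attained by a Salem set. This number
\begin{enumerate}[\rm(a)]
\item equals $2$ if $t$ is transcendental, or is algebraic with a real conjugate;
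\item exceeds $2-\eps$ for all but finitely many $t$, for each $\eps>0$;
\item exceeds $1.588$ for the isosceles right triangle.
\end{enumerate}
\end{corollary}

Two questions remain open. We do not determine $\gamma(L)$ for any individual non-convex integer form of genus one. We also do not know whether Theorem \ref{t-converse} holds for five or more variables.

\subsection{Proof overview and layout of the article}

The existence results come first. In Section \ref{s-measures} we prove Theorem \ref{t-genus} by repeatedly resampling a random point of $E^g$, keeping one linear combination of its coordinates fixed at each step. This is a measure-theoretic relative of the argument in \cite{GHIM}. We also show that a measure with Fourier decay and no proper zeros has very few approximate zeros. Section \ref{s-converse} turns this into a large finite free set, by Varnavides' averaging \cite{Varnavides} followed by deletion.

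Section \ref{s-generic} proves Theorem \ref{t-generic}. The idea is to regard the coefficients as indeterminates. Indeterminates have no signs, so Behrend's convexity argument applies to them. The resulting free sets have small sumsets, and both properties survive specialization of the coefficients outside a hypersurface.

Theorem \ref{t-construct}, proved in Section \ref{s-branch}, needs a new construction. At a given stage, the set consists of $P=M^\gamma$ clusters of density about $1/M$, and every zero lies within one cluster. In a Cantor construction the clusters are intervals. They all use the same $M$ frequencies, and random translations give Fourier coefficients of size $P^{-1/2}$. Our clusters are instead Bohr sets, and each is subdivided using its own frequency. Their spectra can then be spread over $PM$ frequencies with little overlap, so the coefficients have size about $1/P=(PM)^{-\gamma/(1+\gamma)}$. The use of many frequencies to reduce overlap goes back to Kaufman \cite{Kaufman}, and the final moment argument follows Kahane \cite{Kahane}. Section \ref{s-cor} contains the proofs of Corollaries \ref{c-four} and \ref{c-triangle}.

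We write $e(z)=\exp(2\pi i\operatorname{Re}z)$ and $\wh\mu(\xi)=\int e(-\xi x)\,d\mu(x)$ for $\xi\in\K$. Closed balls are denoted by $B(x,R)$, and $\|a\|_1=\sum|a_i|$. Unlabelled constants $c,C$ may change from line to line.

\section{Detecting proper zeros with measures}\label{s-measures}

\subsection{An estimate near the diagonal}

Fix $\chi\in C_c^\infty(\K)$ with $\chi\ge0$ and $\chi=1$ on $B(0,1)$, and put $\chi_\rho=\chi(\cdot/\rho)$. The next lemma lets us discard zeros with a repeated entry. An estimate of the same kind appears in \cite[Section 2]{LP}.

\begin{lemma}\label{l-diag}
Let $0<s<d$.
\begin{enumerate}[\rm(a)]
\item The average of $\jb{\cdot}^{-s}$ over $B(\xi,R)$ is at most $C_s(\jb\xi+R)^{-s}$.
\item If $s>2d/k$ and $b_1,b_2\in\K\setminus\{0\}$, then
\[
\iint|\wh{\chi_\rho}(\eta)|\,\jb{b_1\xi-\eta}^{-s/2}\jb{b_2\xi+\eta}^{-s/2}\jb\xi^{-(k-2)s/2}\,d\eta\,d\xi\longrightarrow0\quad\text{as }\rho\to0.
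\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $R\le\jb\xi/2$, the function in (a) is comparable to $\jb\xi^{-s}$ on the ball. Otherwise the ball lies in $B(0,3R)$, and the average is $O(R^{-s})$. This proves (a).

For (b), note that $|\wh{\chi_\rho}|\le C\sum_{j\ge0}2^{-j}|B_j|^{-1}\mathbf 1_{B_j}$, where $B_j=B(0,2^j/\rho)$. By (a) and the Cauchy--Schwarz inequality, the integral in $\eta$ is at most $C(\jb\xi+1/\rho)^{-s}\jb\xi^{-(k-2)s/2}$. Since $ks/2>d$, dominated convergence applies.
\end{proof}

\subsection{Proof of Theorem \ref{t-genus}}

\begin{proof}
The statement is vacuous for $g=1$. Let $g\ge2$, and let $\mu$ be a probability measure on $E$ obeying \eqref{decay} with $1/g<s<1$. It has no atoms. Multiplying $\mu$ by suitable nonnegative functions in $C_c^\infty$, we obtain probability measures $\mu_1,\dots,\mu_g$ on $E$ that have disjoint supports and obey \eqref{decay}. Put $\nu=\mu_1\times\dots\times\mu_g$.

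Let $c\in(\R\setminus\{0\})^g$. The law of $c\cdot z$ under $\nu$ has Fourier transform $\prod_j\wh{\mu_j}(c_j\xi)$, so it has a density $p\in L^2$. Let $\nu^c_u$ be the conditional law of $z$ given $c\cdot z=u$. We claim that
\begin{equation}\label{noatom}
\text{for $p(u)\,du$-almost every $u$, each coordinate $z_j$ has no atoms under }\nu_u^c.
\end{equation}
Indeed, the function $q_\eta(u)=p(u)\int e(\eta z_j)\,d\nu_u^c(z)$ has Fourier transform $\wh{\mu_j}(c_j\xi-\eta)\prod_{i\ne j}\wh{\mu_i}(c_i\xi)$, and
\[
\int p(u)^2\iint\chi_\rho(z_j-z_j')\,d\nu_u^c(z)\,d\nu_u^c(z')\,du=\int\wh{\chi_\rho}(\eta)\,\|q_\eta\|_2^2\,d\eta.
\]
The right side tends to $0$ with $\rho$, by Plancherel's theorem and Lemma \ref{l-diag}(b) with $2g$ in place of $k$ and $b_1=-b_2=c_j$. Hence $(\nu_u^c\times\nu_u^c)\{z_j=z_j'\}=0$ for almost every $u$ with $p(u)>0$. This is \eqref{noatom}.

Now take a partition $I_1,\dots,I_g$ that realizes the genus. By maximality, no nonempty proper subset of a block has coefficient sum zero. Let $m=\max_j|I_j|$. List the coefficients of $I_j$ as $b_j^1,\dots,b_j^m$, inserting zeros immediately after the first entry if necessary. The partial sums $c_j^l=b_j^1+\dots+b_j^l$ are then nonzero for $1\le l<m$, and $c_j^m=0$.

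Put $c^l=(c^l_1,\dots,c_g^l)$, and define a Markov chain $Z^1,\dots,Z^m$ in $\R^g$ as follows. The point $Z^1$ has law $\nu$. Given $Z^1,\dots,Z^l$, the point $Z^{l+1}$ has law $\nu_u^{c^l}$ with $u=c^l\cdot Z^l$. Every $Z^l$ then has law $\nu$. Summation by parts gives, almost surely,
\[
\sum_{j=1}^g\sum_{l=1}^mb_j^lZ_j^l=\sum_{l=1}^{m-1}c^l\cdot(Z^l-Z^{l+1})=0.
\]
Points $Z_j^l$ with different $j$ are distinct, because the $\mu_j$ have disjoint supports. Those with the same $j$ are almost surely distinct by \eqref{noatom}. Dropping the terms with $b_j^l=0$ leaves a proper zero of $L$ in $E$.
\end{proof}

\subsection{Counting approximate zeros}

For a bounded, compactly supported function $f$, define
\[
\Lambda_L(f):=\int f(x_1)\cdots f(x_k)\,dx_1\cdots dx_{k-1},\qquad\text{where }x_k=-a_k^{-1}\sum_{i<k}a_ix_i.
\]
If $f$ is smooth, Fourier inversion gives $\Lambda_L(f)=|a_k|^d\int\prod_i\wh f(a_i\xi)\,d\xi$. Fix a smooth probability density $\phi$ supported in $B(0,1/2)$, and put $\phi_R=R^d\phi(R\,\cdot)$.

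\begin{proposition}\label{p-count}
Let $k=3$, or let $k=4$ and $d=1$. Suppose that a compact set $E\subset\K$ contains no proper zero of $L$, and carries a probability measure $\mu$ obeying \eqref{decay} with $0<s<d$ and $s\ne2d/k$. Then
\[
\Lambda_L(\mu*\phi_R)\le CR^{d-ks/2}\qquad\text{for all }R\ge1.
\]
\end{proposition}

\begin{proof}
If $s<2d/k$, this follows directly from \eqref{decay} and the rapid decay of $\wh\phi$.

Let $s>2d/k$. The image of $\mu^{\otimes k}$ under $L$ has integrable Fourier transform $\prod_i\wh\mu(a_i\xi)$, and hence a continuous density $p$. We show that $p(0)=0$. For $i<j$, the image of $\chi_\rho(x_i-x_j)\,d\mu^{\otimes k}(x)$ under $L$ has Fourier transform
\[
\int\wh{\chi_\rho}(\eta)\,\wh\mu(a_i\xi-\eta)\,\wh\mu(a_j\xi+\eta)\,d\eta\ \prod_{l\ne i,j}\wh\mu(a_l\xi).
\]
By Lemma \ref{l-diag}(b), it has a continuous density $p_{ij}^\rho$ that tends uniformly to $0$ as $\rho\to0$. For fixed $\rho$, compactness shows that $|L|$ is bounded away from zero on the set of $x\in E^k$ whose entries are $\rho$-separated. Therefore $p\le\sum_{i<j}p_{ij}^\rho$ in a neighbourhood of $0$. Letting $\rho\to0$ gives $p(0)=0$, that is, $\int\prod_i\wh\mu(a_i\xi)\,d\xi=0$.

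Subtracting this integral, we find that
\[
\Lambda_L(\mu*\phi_R)\le C\int\jb\xi^{-ks/2}\Bigl|1-\prod_i\wh\phi(a_i\xi/R)\Bigr|\,d\xi\le C\int\jb\xi^{-ks/2}\min(1,|\xi|/R)\,d\xi.
\]
Our assumptions give $0<ks/2-d<1$, so the last integral is $O(R^{d-ks/2})$.
\end{proof}

\section{Fourier dimensionality and discrete avoiding sets}\label{s-converse}

\subsection{Digit sets with small sumsets}

For arbitrary coefficients, we need a substitute for an interval of integers. Polynomials of bounded degree in the coefficients provide one. This device is standard in the study of sums of dilates; see for instance \cite{KL}.

\begin{lemma}\label{l-digits}
Let $\cL$ be a finite family of forms, and let $\eps>0$.
\begin{enumerate}[\rm(a)]
\item There are vectors $v\in\K^q$ and $\lambda\in\K^r$, each with $\Q$-linearly independent entries, such that $1\le q\le r\le(1+\eps)q$ and the following holds. For every coefficient $b$ of a form in $\cL$, each $bv_l$ is an integer combination of $\lambda_1,\dots,\lambda_r$.
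\item The ring generated by the coefficients contains a finite set $D$ with $|D|\ge2$ and $|\cL(D)|\le|D|^{1+2\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma_j$ be the additive group generated by the monomials of degree at most $j$ in the coefficients. It is a free abelian group. Its rank $r_j\ge1$ is nondecreasing and grows at most polynomially in $j$, so $r_{j+1}\le(1+\eps)r_j$ for some $j$. Bases $v$ of $\Gamma_j$ and $\lambda$ of $\Gamma_{j+1}$ satisfy (a).

For (b), let $D=\{\sum_ln_lv_l:\ n_l\in\Z,\ 0\le n_l<Q\}$. Then $|D|=Q^q$ and $|\cL(D)|\le CQ^r$, with $C$ independent of $Q$. It remains to take the integer $Q$ large.
\end{proof}

As in the construction of Salem and Spencer \cite{SS}, we group the words in $D^m$ according to the number of times each digit occurs. Let $D^{(m)}$ be a largest group. Its elements are permutations of one another, and
\begin{equation}\label{type}
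|D^{(m)}|\ge(m+1)^{-|D|}|D|^m,\qquad|\cL(D^{(m)})|\le|\cL(D)|^m.
\end{equation}

\subsection{Proof of Theorem \ref{t-converse}}

\begin{proof}
Let $E$ be compact and contain no proper zero of any $L\in\cL$. After rescaling, $E\subset B(0,1/2)$. Suppose that a probability measure $\mu$ on $E$ obeys \eqref{decay}, with $0<s<d$ and $s\ne2d/k$. It suffices to prove that $\gamma\ge s/(2d-s)$, since this is equivalent to $s\le2d\gamma/(1+\gamma)$.

Fix $\eps>0$, take $D$ from Lemma \ref{l-digits}(b), and let $X=D^{(m)}$. The constants below may depend on $\mu$, $\cL$ and $D$, but not on $m$ or on the parameter $R\ge1$.

\emph{Zeros in $X$.} We claim that every nonconstant zero $(x_1,\dots,x_k)\in X^k$ is proper, and that $x_1,\dots,x_{k-1}$ are affinely independent over $\K$. Since the genus is one, such a zero takes at least three values. This proves the claim for $k=3$. If $k=4$, then $X$ lies on a sphere in $\R^m$, so the four points are not collinear. Each of them is an affine combination of the other three. Hence any three are affinely independent, and the claim follows.

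\emph{A bounded weight.} Let $f=\mu*\phi_R$. By Plancherel's theorem, $2\|f\|_2^2\le T:=C_1R^{d-s}$ for a constant $C_1$. The integral of $f$ over $\{f>T\}$ is then at most $1/2$. The function $F=\min(f/T,1)$ is supported in $B(0,1)$, and Proposition \ref{p-count} gives
\begin{equation}\label{F}
\int F\ge cR^{s-d},\qquad\Lambda_L(F)\le CR^{k(s-d)+d-ks/2}\quad(L\in\cL).
\end{equation}

\emph{A random subset of $X$.} Choose $y_1,\dots,y_m$ uniformly in $B(0,1)$ and $y_0$ uniformly in $B(0,1+m\max_{u\in D}|u|)$, all independently. For $u\in\K^m$, put $\Psi(u)=y_0+\sum_jy_ju_j$. Given $\Psi$, form $A\subset X$ by keeping each $u$ independently with probability $F(\Psi(u))$. For $u\in X$, the density of $\Psi(u)$ is at least $cm^{-d}$ on $B(0,1)$. Thus
\[
\E|A|\ge cm^{-d}|X|R^{s-d}.
\]

Consider a nonconstant zero $(x_1,\dots,x_k)\in X^k$ of some $L\in\cL$. By the claim, there are coordinates $j_1,\dots,j_{k-2}$ for which the matrix with rows $(1,x_{i,j_1},\dots,x_{i,j_{k-2}})$, $i<k$, is invertible. This matrix belongs to a finite set depending only on $D$. Conditioning on the $y_j$ with $j\notin\{0,j_1,\dots,j_{k-2}\}$, we see that $(\Psi(x_1),\dots,\Psi(x_{k-1}))$ has density at most $Cm^{-d}$.

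The map $\Psi$ sends zeros to zeros, and the $x_i$ are distinct. Hence all $k$ points are kept with probability at most $Cm^{-d}\Lambda_L(F)$. There are at most $|\cL|\,|X|^{k-1}$ zeros in $X$. By \eqref{F}, the number $Z$ of nonconstant zeros in $A$ satisfies
\[
\E Z\le C\bigl(|X|R^{s/2-d}\bigr)^{k-2}\,\E|A|.
\]
Define $R$ by $R^{d-s/2}=C_2|X|$, where the constant $C_2$ is so large that $\E Z\le\frac12\E|A|$. Deleting one point from each nonconstant zero, we obtain for some outcome an $\cL$-free set $A'\subset X$ with
\[
|A'|\ge cm^{-d}|X|^{s/(2d-s)},\qquad|\cL(A')|\le|D|^{(1+2\eps)m}.
\]
Use \eqref{type}, and let $m\to\infty$ and then $\eps\to0$. This gives $\gamma\ge s/(2d-s)$. The formula for $\sigma(\cL)$ follows from this bound and Theorem \ref{t-construct}.
\end{proof}

\noindent\emph{Remark:} For $k\ge5$, a sphere can contain nonconstant zeros whose affine span has dimension less than $k-2$. These are not controlled by $\Lambda_L(F)$, and they are the main obstacle to extending the theorem.

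\section{Cantor-type sets avoiding generic patterns}\label{s-generic}

Call a form \emph{primitive}, with partition $\cP$, if the sets $I$ with $\sum_{i\in I}a_i=0$ are exactly the unions of blocks of $\cP$. Its genus is then $|\cP|$, and its trivial zeros are the tuples that are constant on each block. It follows that Cartesian products of free sets are free. Every form of genus one is primitive.

\subsection{Avoiding sets in polynomial rings}

Behrend's argument \cite{Behrend} needs convexity under only one real embedding of the coefficients.

\begin{lemma}\label{l-behrend}
Let $b_1,\dots,b_h$, $h\ge2$, be nonzero elements of a field $K$ with sum zero. Suppose there is a field embedding $\iota:K\to\R$ such that all the $\iota(b_i)$ but one have the same sign. If $D$ is a finite subset of a vector space over $K$, then every solution of $\sum b_ix_i=0$ in $D^{(m)}$ is constant.
\end{lemma}

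\begin{proof}
Identify the span of $D$ with $K^N$, and apply $\iota$ to each coordinate. This maps $D^{(m)}$ injectively into a Euclidean sphere in $\R^{Nm}$. A solution now expresses one point of the sphere as a convex combination of the others, with positive weights. By strict convexity, all the points coincide.
\end{proof}

\begin{proposition}\label{p-generic}
There are nonzero integer polynomials $\Pi_n$ on $V_\cP$, of degree at most $\exp(Cn^k)$, with the following property. If $\Pi_n(a)\neq0$, then $L_a$ is a primitive form with partition $\cP$, and $\gamma(L_a)\ge1/g-C/n$. Here $C=C(k)$.
\end{proposition}

\begin{proof}
Choose an index $i_j$ in each block $I_j$. For the other $\nu=k-g$ indices, let $X_i$ be independent indeterminates, and put $X_{i_j}=-\sum_{i\in I_j\setminus\{i_j\}}X_i$. Consider the forms
\[
\mathbf L_j(x)=\sum_{i\in I_j}X_ix_i=\sum_{i\in I_j\setminus\{i_j\}}X_i(x_i-x_{i_j}),\qquad\mathbf L=\mathbf L_1+\dots+\mathbf L_g.
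\]
Grade $\Z[X]$ by $\Z/g\Z$, giving $X_i$ weight $j$ when $i\in I_j$. Let $D$ consist of the polynomials of weight $0$ that have degree less than $gn$ in each indeterminate and coefficients in $\{0,\dots,2^n-1\}$. Some indeterminate has weight $1$, so exactly $(gn)^\nu/g$ monomials are allowed. An element of $\mathbf L(D)$ has degree at most $gn$ in each indeterminate, and coefficients of modulus less than $\nu2^n$. Therefore
\begin{equation}\label{Dsize}
|D|=2^{n(gn)^\nu/g},\qquad|\mathbf L(D)|\le(\nu2^{n+1})^{(gn+1)^\nu},\qquad\frac{\log|D|}{\log|\mathbf L(D)|}\ge\frac1g-\frac Cn.
\end{equation}

Let $x$ be a zero of $\mathbf L$ in $D^{(m)}$. The coordinates of $\mathbf L_j(x)$ have weight $j$, so each $\mathbf L_j(x)$ vanishes separately. Embed $\Q(X)$ in $\R$ by sending the indeterminates to algebraically independent positive numbers. Lemma \ref{l-behrend} then applies to each $\mathbf L_j$, and shows that $x$ is constant on each block.

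Let $\Pi_n$ be the product of the nonzero elements of $\mathbf L(D)$. The degree bound follows from \eqref{Dsize}, because $\nu+1\le k$. Suppose that $\Pi_n(a)\ne0$. Since $0,1\in D$, every sum $\sum_{i\in I}X_i$ belongs to $\mathbf L(D)$. Such a sum is the zero polynomial only when $I$ is a union of blocks. Hence all $a_i$ are nonzero, and $L_a$ is primitive with partition $\cP$.

Evaluation at $a$ is injective on $D$, since $X_1(p-p')\in\mathbf L(D)$ for $p,p'\in D$. Let $A_m\subset\R^m$ be the image of $D^{(m)}$. As $\Pi_n(a)\ne0$, every zero of $L_a$ in $A_m$ comes from a zero of $\mathbf L$ in $D^{(m)}$. So $A_m$ is $L_a$-free, and $|L_a(A_m)|\le|\mathbf L(D)|^m$. Letting $m\to\infty$ and using \eqref{type} and \eqref{Dsize} completes the proof.
\end{proof}

\subsection{Transfer to the integers}

The sets just constructed may be very sparse. A random linear map, of the kind used in Ruzsa's work on Freiman's theorem, compresses them into an interval not much longer than their sumset.

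\begin{lemma}\label{l-compress}
Let $L=L_a$ be a real primitive form. Let $A\subset\R^m$ be a finite $L$-free set with $|A|\ge2$, and put $S=|L(A)|$. There is a constant $C=C(A,L)$ such that for each $n\ge1$ there is a set $U\subset\Z\cap[0,CnS^n]$ with $|U|=|A|^n$ and
\begin{equation}\label{gap}
|L(u)|>\|a\|_1\quad\text{whenever $u\in U^k$ is not constant on each block.}
\end{equation}
If $a\in\Z^k$, then $r_L(N)=N^{\gamma(L)+o(1)}$.
\end{lemma}

\begin{proof}
Every nonzero $v\in L(A^n)=L(A)^n$ has a coordinate of modulus at least some $c=c(A,L)>0$. If $y$ is uniform in $[-1,1]^{mn}$, then $|y\cdot v|\le\eta$ with probability at most $\eta/c$. Take $\eta=c/(2S^n)$, and fix $y$ such that $|y\cdot v|>\eta$ for all these $v$.

For $x\in A^n$, let $u(x)=\lfloor2\|a\|_1\eta^{-1}\,y\cdot x\rfloor$. If $(x_1,\dots,x_k)$ is not constant on each block, then $|L(u(x_1),\dots,u(x_k))|>\|a\|_1$. Applying this to $(x',x,\dots,x)$ shows that $u$ is injective. A translate of its image is the required set $U$.

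For integer forms, it follows that $r_L(N)\ge N^{\gamma(L)-o(1)}$. Conversely, a free set $A\subset\{1,\dots,N\}$ has $|L(A)|\le\|a\|_1N$, so $|A|\le(\|a\|_1N)^{\gamma(L)}$.
\end{proof}

\subsection{Transfer to the continuum}

Let $M_n\ge2$ be integers, and let $U_n\subset\{0,\dots,M_n-1\}$ be nonempty. Start from $[0,1]$. At step $n$, divide each surviving interval into $M_n$ equal closed intervals, and keep those whose indices lie in $U_n+\ell\pmod{M_n}$. The shift $\ell$ is uniform in $\{0,\dots,M_n-1\}$, and all shifts are independent. Let $E$ be the limit set, and let $\mu$ be its natural probability measure. We use the following special case of \cite[Theorem 2.1]{Shmerkin}.

\begin{theorem}[Shmerkin]\label{t-shm}
Suppose that
\[
\frac{\log M_{n+1}}{\log(M_1\cdots M_n)}\to0\qquad\text{and}\qquad\frac{\log(|U_1|\cdots|U_n|)}{\log(M_1\cdots M_n)}\to\alpha>0.
\]
Then almost surely $\mu$ obeys \eqref{decay} for $\xi\in\Z$, for every $s<\alpha$.
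\end{theorem}

Multiplying $\mu$ by a smooth function supported in $(0,1)$ extends the decay to real $\xi$. The natural covers give $\dimH E\le\alpha$. So $E$ is almost surely a Salem set of dimension $\alpha$. The next argument follows the scheme of \cite{Shmerkin,LP}.

\begin{proposition}\label{p-cantor}
For each real primitive form $L$, there is an $L$-free Salem set of dimension $\gamma(L)$.
\end{proposition}

\begin{proof}
Let $c_0$ be the least nonzero value of $|\sum_{i\in I}a_i|$, and put $\kappa=c_0/(3\|a\|_1)$. Lemma \ref{l-compress} provides integers $M_n>1/\kappa$ and sets $U_n\subset\Z\cap[0,\kappa M_n]$ that obey \eqref{gap} and satisfy $\log|U_n|/\log M_n\to\gamma(L)$. By repeating terms, we may assume that $M_n=O(n)$. Theorem \ref{t-shm} then gives a Salem set $E$ of dimension $\gamma(L)$.

Let $x\in E^k$ be a zero of $L$. For each $i$, choose a nested sequence of construction intervals containing $x_i$. We show by induction that the intervals of step $n$ are the same within each block. Suppose this holds at step $n-1$. The index of the next interval for $x_i$ is
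\[
j_i=u_i+\ell_i-M_n\omega_i,\qquad u_i\in U_n,\quad\omega_i\in\{0,1\},
\]
where the shifts $\ell_i$ are constant on each block. The equation $L(x)=0$ gives $|L(j)|\le\|a\|_1$, and $L(j)=L(u)-M_nL(\omega)$. If $L(\omega)\ne0$, then $|L(j)|\ge\frac23c_0M_n>\|a\|_1$, which is impossible. Hence $|L(u)|\le\|a\|_1$. By \eqref{gap}, $u$ is constant on each block, and so is $j$. This completes the induction, and shows that $x$ is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{t-generic} and Corollary \ref{c-generic}}

\begin{proof}
Parts (a) and (b) follow from Proposition \ref{p-generic}, combined with Proposition \ref{p-cantor} and Lemma \ref{l-compress} respectively, after increasing $C$. If no $\Pi_n(a)$ vanishes, then Proposition \ref{p-cantor} gives a free Salem set of dimension $\gamma(L_a)\ge1/g$. Equality holds by Theorem \ref{t-genus}.

The zero sets of the $\Pi_n$ have measure zero, which gives the first assertion of the corollary. For the second, we may assume that $H$ is large. Take $n=\lfloor((\log H)/(2C))^{1/k}\rfloor$, so that $\deg\Pi_n\le H^{1/2}$. The number of integer points under consideration is comparable to $H^{k-g}$. By the Schwartz--Zippel lemma, $\Pi_n$ vanishes at no more than $H^{1/2}(2H+1)^{k-g-1}$ of them. Part (b) applies to all the others.
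\end{proof}

\section{Salem sets with branching frequencies}\label{s-branch}

In this section $\cL$ is a finite family of forms of genus one, $\gamma=\gamma(\cL)$, and $s=2d\gamma/(1+\gamma)$. For $z\in\T^r=(\R/\Z)^r$, let $\|z\|$ be the largest distance of a coordinate from $0$. For $\lambda\in\K^r$, define the homomorphism
\[
\varpi_\lambda:\K\to\T^r,\qquad\varpi_\lambda(x)=(\operatorname{Re}\lambda_1x,\dots,\operatorname{Re}\lambda_rx).
\]
Suppose the entries of $\lambda$ are $\Q$-linearly independent. By Weyl's criterion, $\varpi_\lambda(x)$ then becomes equidistributed in $\T^r$ as $x$ ranges over large balls.

\subsection{Partial avoidance by Bohr sets}

\begin{lemma}\label{l-block}
For each $\eps\in(0,1/2)$, there exist an integer $P\ge1/\eps$, a vector $\lambda\in\K^r$ with $\Q$-linearly independent entries, a number $\delta\in(0,1/4)$, points $z_1,\dots,z_P\in\T^r$, and a function $G\in C^\infty(\T^r)$, such that the following hold with $M:=G(0)$.
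\begin{enumerate}[\rm(i)]
\item $G\ge0$, $\wh G\ge0$, $\wh G(0)=1$, and $G$ is supported in $\{\|z\|\le\delta\}$.
\item $|\log P/\log M-\gamma|\le\eps$ and $(4\delta)^r\le M^{-1+\eps}$.
\item Let $L\in\cL$, $L(x)=0$ and $\tau\in\T^r$. If $\|\varpi_\lambda(x_i)-z_{b_i}-\tau\|\le\delta$ for every $i$, then all the $b_i$ are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v\in\K^q$ and $\lambda\in\K^r$ from Lemma \ref{l-digits}(a), applied with $\eps/4$. There is a constant $C_0\ge1$ such that, for all $\delta>0$ and $L\in\cL$,
\begin{equation}\label{bohr}
\|\varpi_\lambda(y_i)\|<2\delta\text{ for all }i\quad\Longrightarrow\quad\|\varpi_v(L(y))\|<C_0\delta.
\end{equation}
Choose a free set $A=\{\alpha_1,\dots,\alpha_P\}$ with $\gamma-\eps/4\le\log P/\log S\le\gamma$, where $S=|\cL(A)|$. Passing to a Cartesian power makes $P$ as large as we wish. After applying a linear functional that is injective on $A\cup\cL(A)$, we may assume that $A\subset\K$.

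Define $\delta$ by $(2C_0\delta)^q=1/(2S)$. For each $u\ne0$, the set of $\Theta\in\K$ with $\|\varpi_v(\Theta u)\|<C_0\delta$ has density $1/(2S)$. We can therefore fix $\Theta$ with
\begin{equation}\label{Theta}
\|\varpi_v(\Theta u)\|\ge C_0\delta\quad\text{for all }u\in\cL(A)\setminus\{0\}.
\end{equation}
Set $z_b=\varpi_\lambda(\Theta\alpha_b)$. To verify (iii), choose $y_0\in\K$ with $\|\varpi_\lambda(y_0)-\tau\|<\delta$, and put $y_i=x_i-\Theta\alpha_{b_i}-y_0$. Then \eqref{bohr} applies, and $L(y_1,\dots,y_k)=-\Theta L(\alpha_{b_1},\dots,\alpha_{b_k})$. By \eqref{Theta}, this value is zero. Since $A$ is free, the $b_i$ are equal.

Fix a smooth probability density $\varphi$ supported in $[-1,1]$ with $\wh\varphi\ge0$. Let $G$ be the periodization of $\prod_{l=1}^r\delta^{-1}\varphi(t_l/\delta)$. Then (i) holds, and $M=(\varphi(0)/\delta)^r$ is a fixed multiple of $S^{r/q}$. Hence (ii) holds once $P$ is large enough.
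\end{proof}

We call these data a \emph{building block}. Note that $M=\sum_{\bm\in\Z^r}\wh G(\bm)$. Since $\bm\cdot\lambda\ne0$ for $\bm\ne0$, there is $\eta>0$ such that
\begin{equation}\label{eta}
\sum_{|\bm\cdot\lambda|<\eta}\wh G(\bm)\le2.
\end{equation}
The moments $K_N=\bigl(M^{-1}\sum_\bm\wh G(\bm)|\bm\cdot\lambda|^N\bigr)^{1/N}$ are finite for all integers $N\ge1$.

Choose a sequence of building blocks, indexed by $n\ge1$, with $\eps\to0$. Repeat each block so many times that every one of the countably many sequences
\begin{equation}\label{slow}
P_n,\quad M_n,\quad\eta_n^{-1},\quad|\lambda^{(n)}|/\delta_n,\quad K_{n,1},\ K_{n,2},\ \dots\qquad\text{is }O(n).
\end{equation}
For this, it suffices to begin using the $j$th block only when $n$ exceeds the first $j$ of these quantities for that block. Put
\[
\bP_n=P_1\cdots P_n,\qquad\bM_n=M_1\cdots M_n,\qquad R_n=(\bP_n\bM_n)^{1/d},
\]
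with empty products equal to $1$. Since $P_n\to\infty$, we have $C^n=R_n^{o(1)}$ for each constant $C\ge1$. By \eqref{slow} and (ii), also $R_{n+1}=R_n^{1+o(1)}$ and $\bP_n=R_n^{s/2+o(1)}$.

For $0<\beta<s/2$, fix $\kappa=\kappa(\beta)>1$ with $\kappa\beta<s/2$. It follows that for each $C\ge1$ there is $C'=C'(C,\beta)$ such that
\begin{equation}\label{absorb}
C^{n+1}\bP_n^{-1}\log(2+|\xi|)\le C'\jb\xi^{-\beta}\qquad\text{for all $n\ge0$ and }|\xi|\le R_{n+1}^\kappa.
\end{equation}

\subsection{Choice of the frequencies}

Let $W_n=\prod_{j=1}^n\{1,\dots,P_j\}$ be the set of words of length $n$, and let $w|j$ be the prefix of $w$ of length $j$. We will attach a frequency $\theta_w\in B(0,R_n)$ to each $w\in W_n$. These frequencies determine functions $H_w$, which will majorize the Fourier transforms of the clusters. Put $h(\xi)=(1+|\xi|^2)^{-2}$ and
\[
\mathcal S_n^\theta u(\xi)=\sum_\bm\wh{G_n}(\bm)\,u(\xi-\theta\,\bm\cdot\lambda^{(n)}),\qquad H_\emptyset=h,\qquad H_{wb}=\mathcal S_{n+1}^{\theta_w}H_w\quad(w\in W_n).
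\]
Observe that $H_{wb}$ does not depend on the last letter $b$. Let $\Phi_n=\bP_n^{-1}\sum_{w\in W_n}H_w$.

The function $h$ is the Fourier transform of a nonnegative integrable function. Multiplying that function by $\prod_{j\le n}G_j(\varpi_{\lambda^{(j)}}(\theta_{w|(j-1)}x))$ shows that the same is true of $H_w$. For $w\in W_n$, we therefore have
\begin{equation}\label{Hbasic}
\|H_w\|_\infty=H_w(0),\qquad\|H_w\|_1=\bM_n\|h\|_1,\qquad H_w(\xi)\le CH_w(\xi')\ \text{ if }|\xi-\xi'|\le1.
\end{equation}
The last inequality is inherited from $h$, with an absolute constant.

\begin{proposition}\label{p-freq}
The frequencies can be chosen so that the following hold for all $n\ge0$, all $w\in W_n$ and all $0<\beta<s/2$. The constants do not depend on $n$ or $w$.
\begin{enumerate}[\rm(a)]
\item $H_w(\xi)\le C_\beta\jb\xi^{-2}$ for $|\xi|\ge R_n^{\kappa(\beta)}$.
\item $\|H_w\|_\infty\le C_1^n$.
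\item $\Phi_n(\xi)\le C_\beta^{n+1}\jb\xi^{-\beta}$ for all $\xi\in\K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) holds for any choice. Indeed, $H_w(\xi)=\bM_n\,\E h(\xi-\Omega)$, where $\Omega=\sum_{j\le n}\theta_{w|(j-1)}\omega_j$. Here the $\omega_j$ are independent, and $\omega_j$ equals $\bm\cdot\lambda^{(j)}$ with probability $\wh{G_j}(\bm)/M_j$. By Minkowski's inequality and \eqref{slow}, $\|\Omega\|_{L^N}\le C_Nn^2R_n$. Splitting according to whether $|\Omega|\le|\xi|/2$, we get
\[
H_w(\xi)\le\bM_n\Bigl(16|\xi|^{-4}+\bigl(2C_Nn^2R_n/|\xi|\bigr)^N\Bigr).
\]
For $|\xi|\ge R_n^\kappa$, we have $\bM_n\le|\xi|^2$ and $n^2R_n\le C|\xi|^{1-c}$, where $c,C>0$ depend on $\kappa$. Taking $N\ge4/c$ proves (a).

We choose the frequencies level by level. Suppose that $H_w$ has been defined for all $w\in W_n$ and satisfies (b). Let $\theta$ be uniform in $B(0,R_n)$, and let $\mathcal M$ be the centred maximal operator. For a continuous $u\ge0$, the expectation of $u(\xi-\theta\omega)$ is the average of $u$ over $B(\xi,R_n|\omega|)$. It is always at most $\mathcal Mu(\xi)$, and it is at most $\|u\|_1(\eta_{n+1}R_n)^{-d}$ when $|\omega|\ge\eta_{n+1}$. If $\|u\|_1=\bM_n\|h\|_1$, then \eqref{eta}, \eqref{slow} and the definition of $R_n$ give
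\begin{equation}\label{average}
\E\,\mathcal S_{n+1}^\theta u(\xi)\le2\mathcal Mu(\xi)+\frac{M_{n+1}\bM_n\|h\|_1}{(\eta_{n+1}R_n)^d}\le2\mathcal Mu(\xi)+\frac{C(n+1)^3}{\bP_n}.
\end{equation}

Since $\bP_n\ge2^n$, the last term is at most a constant $C_2$. Set $C_1=4+2C_2$. Taking $u=H_w$ gives $\E\,\mathcal S_{n+1}^\theta H_w(0)\le\frac12C_1^{n+1}$. Hence the set
\[
\{\theta\in B(0,R_n):\ \mathcal S_{n+1}^\theta H_w(0)\le C_1^{n+1}\}
\]
has at least half the measure of the ball. Choose $\theta_w$ uniformly from this set, independently for different $w\in W_n$. By \eqref{Hbasic}, every outcome satisfies (b) at level $n+1$.

For fixed $\xi$, the variables $Y_w=C_1^{-n-1}\mathcal S_{n+1}^{\theta_w}H_w(\xi)$ are independent and take values in $[0,1]$. On this interval $\exp(y)\le1+2y$, so $\E\exp(\sum Y_w)\le\exp(2\sum\E Y_w)$. Thus
\[
\mathbb P\Bigl(\sum_wY_w>2\sum_w\E Y_w+C_3\log(2+|\xi|)\Bigr)\le(2+|\xi|)^{-C_3}.
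\]
For a large absolute constant $C_3$, these probabilities sum to less than $1$ over the lattice $\Z^d\subset\K$. Fix an outcome for which none of the events occurs. This choice does not depend on $\beta$.

Restricting $\theta$ to at least half of the ball at most doubles the expectation of a nonnegative function. So \eqref{average}, applied to $u=\Phi_n$, gives
\begin{equation}\label{recursion}
\Phi_{n+1}(\xi)\le8\mathcal M\Phi_n(\xi)+C^{n+1}\bP_n^{-1}\log(2+|\xi|)\qquad(\xi\in\Z^d).
\end{equation}
Let $A_n=\sup_\xi\jb\xi^\beta\Phi_n(\xi)$. Lemma \ref{l-diag}(a) shows that $\mathcal M\Phi_n\le C_\beta A_n\jb\cdot^{-\beta}$. At lattice points with $|\xi|\le R_{n+1}^\kappa$, we use \eqref{recursion} and \eqref{absorb}. At the other lattice points, we use (a). Passing to all $\xi$ by \eqref{Hbasic}, we obtain $A_{n+1}\le C_\beta(A_n+1)$. As $A_0<\infty$, this proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{t-construct}}

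\begin{proof}
Fix the frequencies from Proposition \ref{p-freq}. The set will be built from random shifts of the Bohr sets. We also use random cutoffs, so that the diameters of the clusters tend to zero.

\emph{Construction.} To each $w\in W_n$, attach a uniform point $\tau_w\in\T^{r_{n+1}}$ and a point $U_w\in\K$ with a fixed smooth density supported in $B(0,1)$. All these variables are independent. Put $t_\emptyset=0$ and
\[
t_{wb}=t_w+2^{-n-1}U_w,\qquad\zeta_{wb}(x)=\varpi_{\lambda^{(n+1)}}(\theta_wx)-z_b^{(n+1)}-\tau_w.
\]
Define
\[
E_w=\bigl\{x\in B(t_w,2^{-n}):\ \|\zeta_{w|j}(x)\|\le\delta_j\text{ for }1\le j\le n\bigr\},\qquad E=\bigcap_{n\ge0}\ \bigcup_{w\in W_n}E_w.
\]
These sets are compact, and $E_{wb}\subset E_w$.

Let $\psi_n$ be the density of $\sum_{j>n}2^{-j}U_j'$, where the $U_j'$ are independent copies of $U_\emptyset$. Then $\psi_n=2^{nd}\psi_0(2^n\cdot)$ is smooth and supported in $B(0,2^{-n})$, and $\E\psi_{n+1}(x-2^{-n-1}U_w)=\psi_n(x)$. Set
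\[
f_w(x)=\psi_n(x-t_w)\prod_{j=1}^nG_j(\zeta_{w|j}(x)),\qquad\mu_n=\bP_n^{-1}\sum_{w\in W_n}f_w.
\]
The function $f_w$ is supported in $E_w$. It depends only on the variables attached to proper prefixes of $w$, and averaging $f_{wb}$ over $(\tau_w,U_w)$ gives $f_w$. Thus $\mu_n$ is a nonnegative martingale. Applying martingale convergence to a countable dense family of test functions, we see that $\mu_n$ almost surely converges weakly to a finite measure $\mu$ supported on $E$.

\emph{Avoidance.} Let $x\in E^k$ be a zero of some $L\in\cL$. Fix $n$, and choose $w_i\in W_n$ with $x_i\in E_{w_i}$. Suppose these words have a common prefix $w$ of length $j<n$. Then $(\theta_wx_1,\dots,\theta_wx_k)$ is also a zero of $L$, and Lemma \ref{l-block}(iii) shows that the next letters agree. Hence all the $w_i$ are equal, and $x_1,\dots,x_k$ lie in a ball of radius $2^{-n}$. Since $n$ is arbitrary, $x$ is constant.

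\emph{Fourier decay.} Fix $0<\beta<s/2$ and $\xi\in\K$. We have $|\wh{\psi_n}|\le Ch(2^{-n}\cdot)\le C16^nh$. Expanding each $G_j$ in its Fourier series gives the deterministic bound $|\wh{f_w}|\le C16^nH_w$ for $w\in W_n$. Write
\[
\wh{\mu_{n+1}}(\xi)-\wh{\mu_n}(\xi)=\sum_{w\in W_n}\Delta_w,\qquad\Delta_w=\bP_{n+1}^{-1}\sum_b\wh{f_{wb}}(\xi)-\bP_n^{-1}\wh{f_w}(\xi).
\]
Reveal the pairs $(\tau_w,U_w)$ one at a time, in order of increasing length. The $\Delta_w$ are then martingale differences, and
\[
|\Delta_w|\le d_w:=C^{n+1}\bP_n^{-1}\bigl(H_w(\xi)+H_{w1}(\xi)\bigr).
\]
If $|\xi|\le R_{n+1}^\kappa$, then Proposition \ref{p-freq}(b), (c) and \eqref{absorb} give
\[
\sum_{w\in W_n}d_w^2\le C^{n+1}\bP_n^{-1}\bigl(\Phi_n(\xi)+\Phi_{n+1}(\xi)\bigr)\le C_\beta^{n+1}\bP_n^{-1}\jb\xi^{-\beta}\le C_\beta'2^{-n}\jb\xi^{-2\beta}.
\]
If $|\xi|>R_{n+1}^\kappa$, then Proposition \ref{p-freq}(a) bounds the same sum by $C_\beta^{n+1}\bP_n^{-1}\jb\xi^{-4}$. This is again at most $C_\beta'2^{-n}\jb\xi^{-2\beta}$. We sum over $n$ and apply Azuma's inequality to the real and imaginary parts. Since $\wh{\mu_0}=\wh{\psi_0}$ decays rapidly, we obtain
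\begin{equation}\label{moment}
\sup_n\E|\wh{\mu_n}(\xi)|^p\le C_{p,\beta}\jb\xi^{-p\beta}\qquad(2\le p<\infty).
\end{equation}

Taking $\xi=0$ shows that the total masses are bounded in $L^2$. Hence $\E\mu(\K)=1$, and $\mu\ne0$ with positive probability. By Fatou's lemma, \eqref{moment} also holds for $\mu$. Therefore $\jb\cdot^{\beta-3/p}\,\wh\mu\in L^p(\K)$ almost surely. With $\chi$ as in Section \ref{s-measures}, we have $\mu=\chi\mu$, and so $\wh\mu=\wh\chi*\wh\mu$. H\"older's inequality now gives $|\wh\mu(\xi)|\le C\jb\xi^{-\beta+3/p}$, with a random constant. Letting $\beta\to s/2$ and $p\to\infty$ along sequences, we conclude that $\dimF E\ge s$ almost surely on the event $\mu\ne0$.

\emph{Hausdorff dimension.} Put $\rho_n=c/(nR_n)$. If $c$ is small enough, \eqref{slow} shows that for $w\in W_n$ the $\rho_n$-neighbourhood of $E_w$ is contained in
\[
\bigl\{x\in B(0,2):\ \|\zeta_{w|j}(x)\|\le2\delta_j\text{ for }1\le j\le n\bigr\}.
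\]
The expected measure of this set is $|B(0,2)|\prod_{j\le n}(4\delta_j)^{r_j}\le\bM_n^{-1+o(1)}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely the $\rho_n$-neighbourhood of $E$ has measure at most $n^2\bP_n\bM_n^{-1+o(1)}$ for all large $n$. So $E$ can be covered by
\[
C\rho_n^{-d}n^2\bP_n\bM_n^{-1+o(1)}=\bP_n^2R_n^{o(1)}=\rho_n^{-s+o(1)}
\]
balls of radius $\rho_n$. Thus $\dimH E\le s$ almost surely. With positive probability, $E$ is an $\cL$-free Salem set of dimension $s$.
\end{proof}

\section{Four-term equations and triangles}\label{s-cor}

\subsection{Proof of Corollary \ref{c-four}}

\begin{proof}
By Theorems \ref{t-construct} and \ref{t-converse}, $\sigma(L)=2\gamma/(1+\gamma)$, and this value is attained by a Salem set. By Lemma \ref{l-compress}, $r_L(N)=N^{\gamma+o(1)}$. This gives the equivalence. The bound $r_L(N)\ge N^{1/2-o(1)}$ holds for every form considered here \cite{Ruzsa}, so $\sigma(L)\ge2/3$. For $L=3x+y-2z-2w$, Hametner and Solymosi \cite[Theorem 1]{HS} proved that $r_L(N)\ge N^{\alpha-o(1)}$ with $\alpha=\log15/\log125$. For this value, $2\alpha/(1+\alpha)>0.718$.
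\end{proof}

\subsection{Proof of Corollary \ref{c-triangle}}

\begin{proof}
Every form in three variables has genus one. The formula is therefore the case $d=2$ of Theorems \ref{t-construct} and \ref{t-converse}.

(a) Let $t,t'\in\CC\setminus\{0,1\}$, and suppose that each of the fields $\Q(t)$ and $\Q(t')$ embeds in $\R$. Put $\cL=\{L_t,L_{t'}\}$, and take $D\subset\Z[t,t']$ from Lemma \ref{l-digits}(b). Every real form in three variables is convex. Applying Lemma \ref{l-behrend} over each field separately, we see that $D^{(m)}$ is $\cL$-free. By \eqref{type}, $\gamma(\cL)\ge1/(1+2\eps)$, and hence $\gamma(\cL)=1$. Now take $t'=\bar t$.

(b) It suffices to show that any sequence of distinct numbers $t_n\in\CC\setminus\R$ has a subsequence along which $\gamma(\cL_{t_n})\to1$. By a diagonal argument, we may assume that each polynomial in $\Z[X,Y]$ either vanishes at $(t_n,\bar t_n)$ for all large $n$, or is nonzero there for all large $n$. The polynomials of the first kind form a prime ideal $\mathfrak p$. It contains no nonzero polynomial in $X$ alone or in $Y$ alone. Hence the domain $\Z[X,Y]/\mathfrak p$ has characteristic zero and embeds in $\CC$, with $X$ and $Y$ going to transcendental numbers $t$ and $t'$.

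Let $\cL$ and $D$ be as in (a). Represent the elements of $D$ by polynomials, and evaluate them at $(t_n,\bar t_n)$ to obtain a set $D_n$. The coincidences among the elements of $D$, and among the values of the two forms on $D^3$, are determined by the vanishing of finitely many polynomials. For large $n$, the same coincidences therefore occur for $D_n$ and $\cL_{t_n}$. In particular, $|D_n|=|D|$ and $|\cL_{t_n}(D_n)|=|\cL(D)|$, and $D_n^{(m)}$ is $\cL_{t_n}$-free for every $m$. Thus $\gamma(\cL_{t_n})\ge1/(1+2\eps)$ for all large $n$.

(c) K\'arolyi and Solymosi \cite{KS} constructed subsets of $\{0,\dots,n-1\}^2$ with no isosceles right triangle and with $n^{2\alpha-o(1)}$ points, where $\alpha=\log281/\log5202$. Such a set $A$ is $\cL_i$-free, and $|\cL_i(A)|=O(n^2)$. Hence $\gamma(\cL_i)\ge\alpha$, and $4\alpha/(1+\alpha)>1.588$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Behrend} F.~A.~Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. USA} 32 (1946), 331--332.
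\bibitem{CLP} V.~Chan, I.~\L aba and M.~Pramanik, Finite configurations in sparse sets, \emph{J. Anal. Math.} 128 (2016), 289--335.
\bibitem{Cruz} A.~D.~Cruz, Fourier dimension and translation invariant linear equations, arXiv:2411.06302.
\bibitem{Denson} J.~Denson, Large Salem sets avoiding nonlinear configurations, arXiv:2110.09592.
\bibitem{GHIM} A.~Gir\~ao, E.~Hurley, F.~Illingworth and L.~Michel, Abundance: asymmetric graph removal lemmas and integer solutions to linear equations, arXiv:2310.18202.
\bibitem{Green} B.~Green, \emph{100 open problems}, manuscript.
\bibitem{HS} P.~Hametner and J.~Solymosi, Large solution-free sets via combinatorial degenerations, arXiv:2609.13972.
\bibitem{Kahane} J.-P.~Kahane, \emph{Some Random Series of Functions}, 2nd ed., Cambridge University Press, 1985.
\bibitem{KS} G.~K\'arolyi and J.~Solymosi, A Salem--Spencer-type construction for large subsets of integer grids with no isosceles right triangles, arXiv:2607.22828.
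\bibitem{Kaufman} R.~Kaufman, On the theorem of Jarn\'ik and Besicovitch, \emph{Acta Arith.} 39 (1981), 265--267.
\bibitem{Keleti} T.~Keleti, Construction of one-dimensional subsets of the reals not containing similar copies of given patterns, \emph{Anal. PDE} 1 (2008), 29--33.
\bibitem{KL} S.~Konyagin and I.~\L aba, Distance sets of well-distributed planar sets for polygonal norms, \emph{Israel J. Math.} 152 (2006), 157--179.
\bibitem{Korner} T.~W.~K\"orner, Fourier transforms of measures and algebraic relations on their supports, \emph{Ann. Inst. Fourier} 59 (2009).
\bibitem{Kosciuszko} T.~Ko\'sciuszko, Sets with no solutions to some symmetric linear equations, arXiv:2408.10881.
\bibitem{LabaP} I.~\L aba and M.~Pramanik, Arithmetic progressions in sets of fractional dimension, \emph{Geom. Funct. Anal.} 19 (2009), 429--456.
\bibitem{LP} Y.~Liang and M.~Pramanik, Fourier dimension and avoidance of linear patterns, \emph{Adv. Math.} 399 (2022); arXiv:2006.10941.
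\bibitem{Maga} P.~Maga, Full dimensional sets without given patterns, \emph{Real Anal. Exchange} 36 (2010/11), 79--90.
\bibitem{Mathe} A.~M\'ath\'e, Sets of large dimension not containing polynomial configurations, \emph{Adv. Math.} 316 (2017), 691--709.
\bibitem{Ruzsa} I.~Z.~Ruzsa, Solving a linear equation in a set of integers I, \emph{Acta Arith.} 65 (1993), 259--282.
\bibitem{SS} R.~Salem and D.~C.~Spencer, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. USA} 28 (1942), 561--563.
\bibitem{Shmerkin} P.~Shmerkin, Salem sets with no arithmetic progressions, \emph{Int. Math. Res. Not.} 2017, no.~7, 1929--1941.
\bibitem{Varnavides} P.~Varnavides, On certain sets of positive density, \emph{J. London Math. Soc.} 34 (1959), 358--360.
\end{thebibliography}

\end{document}
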